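\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\id}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\title[Limit shape and cutoff for one facilitated KCM]{Limit shape and cutoff for one facilitated kinetically constrained models in higher dimensions}
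\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fredrickson--Andersen one spin facilitated model is neither attractive nor oriented, and the motion of its front has so far been understood only in dimension one. We prove a shape theorem for this model in every dimension $d\ge2$ and for every infection density $q\in(0,1)$. Starting from finitely many infections, the rescaled invaded region converges in probability to a deterministic convex set, inside which the process is at equilibrium in total variation. We also prove cutoff in a box with infected boundary, from the healthy configuration for every $q$, and from the worst initial configuration for $q\ge1/2$. The same results hold for the biased annihilating branching process. The proof combines a duality, an entropy production estimate, and a subadditivity argument in which independence in space replaces independence in time.
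\end{abstract}
\maketitle

\section{Introduction}
\subsection{State of the art and main results}
In the Fredrickson--Andersen one spin facilitated model (FA-1f) \cite{FA}, each vertex of $\Z^d$ is infected or healthy. A vertex with an infected neighbour is resampled at rate one, becoming infected with probability $q$ and healthy with probability $p=1-q$. If the resampling rate is instead the number of infected neighbours, one obtains the biased annihilating branching process (BABP) \cite{NS}. Both are kinetically constrained models (KCMs, see \cite{HT}), reversible with respect to the product measure $\pi$ with infection density $q$.

Martinelli, Shapira and Toninelli \cite{MST} recently reviewed the open problems on these processes out of equilibrium. These include convergence to $\pi$ from a single infection, the growth of the infected region, linear mixing time in higher dimensions, and cutoff. Behind all of them is the expectation that equilibrium invades the healthy region behind a front which moves at a deterministic speed.

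For FA-1f this picture has been established when $d=1$ and $q$ is large. The law of large numbers and the central limit theorem for the front are proved in \cite{BDT}, and cutoff in \cite{Ertul}. For $d\ge2$, convergence to equilibrium from suitable initial laws was proved in \cite{BCMRT} for $q>1/2$, and a linear mixing time in \cite{HTout} for $q$ close to one. To our knowledge, neither a limit shape nor cutoff was known in dimension $d\ge2$ for any $q<1$; see the discussion in \cite[Section 4]{HTout}.

More is known for \emph{oriented} KCMs, which can be coupled exactly with the stationary process behind the front. We refer to \cite{GLM,CM} for cutoff in the East model and to \cite{Ch} for linear mixing. Lin and Smith \cite{LS} have just proved a limit shape and cutoff for the North-East model. Without orientation or attractiveness, additional infections may slow the front down, and the subadditivity behind classical shape theorems \cite{Ri} is not available. The recent general result \cite{BCC} on non-monotone growth is one-dimensional.

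Write $A(t)$ for the set of infected vertices at time $t$. Our first result is the following.

\begin{theorem}[Limit shape]\label{thm:shape}
Consider FA-1f or BABP on $\Z^d$, with $d\ge2$ and $q\in(0,1)$. There is a norm $\|\cdot\|$ on $\R^d$ with the following property. Let $\cK_t=\{x\in\Z^d:\|x\|\le t\}$. For every finite non-empty initial set $A$ and every $\e\in(0,1)$, as $t\to\infty$,
\begin{enumerate}[(a)]
\item $\bbP_A\big(\cK_{(1-\e)t}\subset\bigcup_{s\le t}A(s)\subset\cK_{(1+\e)t}\big)\to1$;
\item the total variation distance between the law of $A(t)\cap\cK_{(1-\e)t}$ and the corresponding marginal of $\pi$ tends to zero.
\end{enumerate}
\end{theorem}

Next consider the chain in $\La_n=\{-n,\dots,n\}^d$ with infected boundary condition. Let $d_n(\nu,t)$ be its total variation distance from equilibrium at time $t$ when the initial law is $\nu$. Call $\nu$ \emph{admissible} if it is a product measure under which each vertex is infected with probability at most $2q$. The Dirac mass $\delta_\emptyset$ on the healthy configuration is always admissible. When $q\ge1/2$, so is every Dirac mass.

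\begin{theorem}[Cutoff]\label{thm:cutoff}
In the setting of Theorem \ref{thm:shape}, let $t_n=n\|e_1\|$. For every $\e\in(0,1)$,
\[
\lim_{n\to\infty}d_n\big(\delta_\emptyset,(1-\e)t_n\big)=1,\qquad
\lim_{n\to\infty}\ \sup_{\nu\text{ admissible}}d_n\big(\nu,(1+\e)t_n\big)=0 .
\]
Thus, for every $q$, the chain started from the healthy configuration has cutoff at time $t_n$. For $q\ge1/2$ it has cutoff at $t_n$ in the usual worst-case sense.
\end{theorem}

\begin{remark}
We do not prove almost sure convergence in Theorem \ref{thm:shape}(a), nor worst-case cutoff for $q<1/2$. We expect both to hold.
\end{remark}

The proof has three steps. First, a duality gives a comparison inequality. Suppose that at some time a set $G$ is resampled from $\pi$, ignoring the constraints. Then erasing all infections outside $G$ can only increase the probability that given vertices stay healthy afterwards. For small $q$ we obtain this only on average over the past, and not conditionally on it.

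Second, an entropy production bound shows that, at most space-time points of the invaded region, resampling a small cube hardly changes the law of the whole configuration. Together, the two facts give a triangle inequality for the tails of passage times.

This inequality carries no independence between successive time intervals, and by itself it does not imply a law of large numbers. In the third step we use instead the independence of distant parallel routes. This is where $d\ge2$ is needed.

Section \ref{sec:dual} contains the comparison inequality, and Section \ref{sec:spread} a rough linear bound on the spread of the infection. The second and third steps are carried out in Sections \ref{sec:restart} and \ref{sec:constant}. The two theorems are proved in Section \ref{sec:end}.

\subsection{Notation}
We identify a configuration with its set $A\subset\Z^d$ of infected vertices. A set is \emph{infected} if it meets $A$, and \emph{healthy} otherwise. We write $x\sim y$ for nearest neighbours and $\partial x=\{y:y\sim x\}$. Distances refer to the sup norm $|\cdot|$, and $[z]\in\Z^d$ is the coordinatewise integer part of $z\in\R^d$.

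For a finite set $S$, the symbols $\pi_S$, $\var_S$, $\cov_S$ denote mean, variance and covariance under $\pi$ in the variables of $S$, the other variables being fixed. We write $\hat\pi_S$ for $\pi_S$ conditioned on $S$ being infected. The measure $\pi^S$ coincides with $\pi$ on $S$ and has no infection elsewhere.

Positive constants $c,C$ depend only on $d$ and $q$, unless otherwise stated, and may change from line to line. For $L\ge2$ we set
\[
\ell_L=\lceil\log^2L\rceil,\qquad r_L=L^{1-1/(4d)}.
\]

\subsection{The Markov process}
A \emph{rule} is a pair $\omega=(N,M)$ of disjoint finite sets. Each rule carries a rate one Poisson clock. When it rings and $N$ is infected, $M$ is resampled from $\pi$. We consider three families of rules, with $x,y$ ranging over $\Z^d$:
\[
\text{FA-1f}:\ (\partial x,\{x\}),\qquad
\text{FA-1f}^*:\ (\{x\},\partial x),\qquad
\text{BABP}:\ (\{y\},\{x\}),\ y\sim x .
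\]
The second model will appear as the dual of the first. Sections \ref{sec:dual}--\ref{sec:constant} apply to all three.

To include boundary conditions, fix $W\subset\Z^d$ and let
\[
\cL f=\sum_{\omega=(N,M)}c_\omega\,(\pi_Mf-f),\qquad c_\omega(A)=\id_{\{N\cap(A\cup W)\neq\emptyset\}}.
\]
The measure $\pi$ is reversible. The case $W=\emptyset$ is the process on $\Z^d$. In general the restriction to $V=\Z^d\setminus W$ is the process in $V$ with infected boundary condition. We write $\nu_t$ for the law at time $t$ when the initial law is $\nu$, and we define the \emph{passage times}
\[
T(x)=\inf\{t\ge0:x\in A(t)\cup W\}.
\]
We use three standard facts.

\emph{Finite speed of propagation.} There is $\kappa\ge1$ such that, for $\rho\ge\kappa t$, the following holds outside an event of probability $Ce^{-\rho}$. The history of a given vertex up to time $t$ is determined by the initial state, the set $W$, the clocks and the coin tosses within distance $\rho$ of it.

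\emph{Infections retreat at finite speed.} An infection can disappear only next to a point of $A\cup W$ which is left unchanged by the update. Each vertex is resampled at rate at most $2d$. By following one infection we see that
\[
R_y(t)=\dist(y,A(t)\cup W)
\]
has upward jumps of size at most one. Moreover $\sup_{s\le t}R_y(s)-R_y(0)$ is dominated by a Poisson variable of mean $2dt$.

\emph{Spectral gap on the ergodic component.} Let
\[
\cD_\La(g)=\sum_{x,y\in\La,\ x\sim y}\pi\big(\id_{\{y\in A\}}\var_xg\big).
\]
FA-1f in a box with healthy boundary, conditioned to have an infection, has a spectral gap bounded below uniformly in the box, for every $q\in(0,1)$ \cite[Section 6]{BCMRT}. Hence, for every box $\La$,
\begin{equation}\label{eq:gap}
\pi\big(\id_{\{\La\text{ infected}\}}(g-\hat\pi_\La g)^2\big)\le C\,\cD_\La(g).
\end{equation}

\section{A general comparison inequality}\label{sec:dual}
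In this section $V=\Z^d\setminus W$ is finite and all sets $A,B,G,S$ are subsets of $V$.

\begin{proposition}\label{prop:comp}
Let $F(A)=\bbP_A(S\text{ stays healthy during }[0,t])$. For every admissible $\nu$, every $\sigma\ge0$ and every $G$,
\[
\nu_\sigma(\pi_GF)\le\pi^G(F).
\]
\end{proposition}

The proof uses the functions
\[
\chi_B(A)=\prod_{x\in B}\Big(1-\frac{\id_{\{x\in A\}}}q\Big)=\Big(-\frac pq\Big)^{|A\cap B|}.
\]
Each factor has mean zero under $\pi$ and equals one when $x$ is healthy. Also $\id_{\{x\notin A\}}=p+q\chi_{\{x\}}(A)$. Therefore
\begin{equation}\label{eq:alg}
\pi_M\chi_B=\id_{\{B\cap M=\emptyset\}}\chi_B,\qquad
\id_{\{N\text{ healthy}\}}\,\chi_B=\bbE\,\chi_{B'},
\end{equation}
where $B'$ is obtained from $B$ by resampling $N$ from $\pi$.

Define a process $B(t)$ as follows. When the clock of $(N,M)$ rings and $B\cap M\ne\emptyset$, the process is killed if $N$ meets $W$, and $N$ is resampled otherwise. Away from $W$, this is the model in which the roles of $N$ and $M$ are exchanged. Thus FA-1f and FA-1f$^*$ are dual to each other, and BABP is dual to itself.

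\begin{lemma}\label{lem:dual}
$e^{t\cL}\chi_B=\bbE_B\big(\chi_{B(t)};\ \text{not killed by time }t\big)$.
\end{lemma}
\begin{proof}
By \eqref{eq:alg}, $c_\omega(\pi_M\chi_B-\chi_B)$ vanishes if $B\cap M=\emptyset$. Otherwise it equals $-c_\omega\chi_B$. This is $-\chi_B$ if $N$ meets $W$, and $\bbE\chi_{B'}-\chi_B$ if it does not. So the generators of the two processes agree on the function $(A,B)\mapsto\chi_B(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
The non-negative combinations of the $\chi_B$ form a closed cone containing the constant $1$. By Lemma \ref{lem:dual} and \eqref{eq:alg}, the cone is preserved by the semigroup and by multiplication by $\id_{\{S\text{ healthy}\}}$. Discretizing time, we get $F=\sum_Ba_B\chi_B$ with all $a_B\ge0$.

If $\nu$ is admissible, then $|\nu(\chi_B)|\le1$ for all $B$. By Lemma \ref{lem:dual} the same holds for $\nu_\sigma$. Hence
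\[
\nu_\sigma(\pi_GF)=\sum_{B\cap G=\emptyset}a_B\,\nu_\sigma(\chi_B)\le\sum_{B\cap G=\emptyset}a_B=(\pi_GF)(\emptyset)=\pi^G(F).\qedhere
\]
\end{proof}

Letting $V\uparrow\Z^d$, we obtain two consequences for $W=\emptyset$ and finite sets $G,G'$. The choice $\nu=\pi^{G'}$, $\sigma=0$ gives
\begin{equation}\label{eq:mono}
\bbP_{\pi^{G'}}(T(x)>t)\le\bbP_{\pi^{G}}(T(x)>t)\qquad\text{if }G\subset G'.
\end{equation}
The average of $\chi_B(A)$ over $B\sim\pi^{G'}$ is $\id_{\{A\cap G'=\emptyset\}}$, and symmetrically in $A$. So Lemma \ref{lem:dual} gives
\begin{equation}\label{eq:hit}
\bbP_{\pi^G}\big(A(t)\cap G'=\emptyset\big)=\bbP_{\pi^{G'}}\big(B(t)\cap G=\emptyset\big).
\end{equation}

\begin{remark}
For BABP, Lemma \ref{lem:dual} is the self-duality of Sudbury and Lloyd \cite{SL}, which is the main tool of \cite[Section 5]{MST}. The version for FA-1f is a direct extension of it. Positivity as a substitute for attractiveness is also the theme of the recent work \cite{GM} on ergodicity of spin systems.
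\end{remark}

\section{Linear spread of the infection}\label{sec:spread}
The estimates of this section hold uniformly in $W$ and in the initial condition. They do not use duality.

\begin{proposition}\label{prop:drift}
There is $\lambda>0$ such that, whenever $A\cup W\ne\emptyset$, for all $y$ and $t$,
\[
\bbE_A\big(e^{\lambda R_y(t)}\big)\le C\big(1+e^{\lambda R_y(0)-ct}\big).
\]
\end{proposition}

An \emph{$\ell$-cell} is a box whose sides contain between $\ell$ and $2\ell$ vertices. We will use the proposition through the following corollary.

\begin{corollary}\label{cor:spread}
After enlarging $\kappa$, the following hold for all large $L$.
\begin{enumerate}[(a)]
\item For all $x,y,t,\rho$, we have $\bbP\big(T(x)+\kappa|x-y|\le t,\ R_y(t)>\rho\big)\le Ce^{-\lambda\rho}$.
\item With probability at least $1-L^{-10}$,
\begin{equation}\label{eq:lip}
T(y)\le T(x)+\kappa|x-y|+\ell_L^3\qquad\text{for all }x,y\in\La_{3L}.
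\end{equation}
\item Let $V=\Z^d\setminus W\subset\La_L$ be a disjoint union of $\ell_L$-cells, and suppose that $R_y(0)\le\ell_L$ for all $y\in V$. At all times $t\ge\ell_L^{d+2}$, the law of $A(t)\cap V$ is within $1/L$ of equilibrium in total variation.
\end{enumerate}
\end{corollary}

\subsection{Entropy estimates}
Given a law $\mu$ and a finite set $\La$, let $f_\La$ be the density of the marginal of $\mu$ on $\La$ with respect to $\pi$. Set
\[
H(\La)=\pi(f_\La\log f_\La),\qquad D(\La)=\cD_\La\big(\sqrt{f_\La}\big),\qquad
e_\omega(\La)=\pi\big(c_\omega\var_M\sqrt{f_\La}\big),
\]
the last for rules contained in $\La$. By convexity, $H$, $e_\omega$ and each term of $D$ increase with $\La$. Also $H(\La)\le C|\La|$ and $e_\omega\le1$. We add a subscript $t$ when the law is $\mu_t$.

For all $x\sim y$ some rule has $y\in N$ and $x\in M$. Hence, when $V=\Z^d\setminus W$ is finite, the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ gives
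\begin{equation}\label{eq:prod}
\frac{d}{dt}H_t(V)\le-cD_t(V).
\end{equation}
The next lemma is a local version, proved by the method of Holley and Stroock \cite{HS}.

\begin{lemma}\label{lem:local}
For all integers $m\ge2$ and all $t\ge0$,
\[
H_t(\La_m)+c\int_0^tD_s(\La_m)\,ds\le H_0(\La_{4m})+Ctm^{d-2}.
\]
The same holds for the process stopped when $\La_{4m}\cap(A\cup W)=\emptyset$.
\end{lemma}
\begin{proof}
By mixing with a small multiple of the stationary process, we may assume that all densities are positive. Let $E_n$ be the sum of $e_\omega(\La_{2n})$ over the rules contained in $\La_{2n}$. Fix $m\le n<2m$ and $\La=\La_{2n}$. Then
\[
\frac d{dt}H_t(\La)=-\sum_{\omega:\,M\cap\La\neq\emptyset}\pi\big(c_\omega\cov_M(f',\log f_\La)\big),\qquad f'=f_{\La\cup N\cup M}.
\]
This also holds for the stopped process, because all these $c_\omega$ vanish on the stopping set. A rule contained in $\La$ contributes at most $-4e_\omega(\La)$.

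There are at most $Cm^{d-1}$ other rules in the sum, all contained in $\La_{2n+2}$. For each of them, write the covariance as an average over pairs of configurations which agree off $M$. Let $a\ge b$ be the values of $f_\La$ on such a pair, and $a',b'$ the corresponding values of $f'$. Since $N\cup M$ has bounded size, $b'\le Cb$. The pair contributes positively only if $b'>a'$, and then
\[
(b'-a')\log\frac ab\le C\big(\sqrt{b'}-\sqrt{a'}\big)\sqrt b\,\log\frac ab\le C\big(\sqrt{b'}-\sqrt{a'}\big)\sqrt a .
\]
By the Cauchy--Schwarz inequality, the rule contributes at most $C\sqrt{e_\omega(\La_{2n+2})}$. Therefore
\[
\frac d{dt}H_t(\La_{2n})\le-E_n+C\min\Big\{\sqrt{m^{d-1}(E_{n+1}-E_n)},\ m^{d-1}\Big\}.
\]

Multiply by $\alpha_n=2m-n$ and sum over $m\le n<2m$, using the second term of the minimum only for $n=2m-1$. With $\beta_n=\sum_{n<k<2m}\alpha_k$, we have $\alpha_n^2\le4\beta_n$ for $n<2m-1$, and $\sum\beta_n(E_{n+1}-E_n)\le\sum\alpha_nE_n$. Young's inequality gives
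\[
\frac d{dt}\sum_n\alpha_nH_t(\La_{2n})\le-\frac12\sum_n\alpha_nE_n+Cm^d .
\]
Integrate, divide by $\sum\alpha_n\ge m^2/2$, and use $E_n\ge cD(\La_m)$.
\end{proof}

As in \cite{BCMRT}, we compare $H$ and $D$ by splitting space into cells.

\begin{lemma}\label{lem:cells}
Let $\La$ be a disjoint union of $\ell$-cells and let $Z$ be the set of healthy cells. Let $\cG$ be an event determined by $Z$, with $\mu(\cG)\ge1/2$. The entropy of $\mu(\cdot\,|\,\cG)$ on $\La$ is at most
\[
C\ell^d\big(D(\La)+\mu(|Z|\mid\cG)\big)+C|\La|p^{\ell^d}.
\]
\end{lemma}
\begin{proof}
Use the chain rule. The law of $Z$ contributes at most the mean of $-\log\pi(Z=z)$, and $-\log\pi(Z=z)\le C\ell^d|z|+C|\La|p^{\ell^d}$.

Given $Z=z$, the measure $\pi$ is the product of the measures $\hat\pi_Q$ over the infected cells $Q$. By \eqref{eq:gap} and \cite[Corollary A.4]{DS}, each factor has logarithmic Sobolev constant at most $C\ell^d$. By tensorization, so does the product. Summing over $z$, the conditional entropies contribute at most $C\ell^dD(\La)/\mu(\cG)$.
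\end{proof}

Let $K$ be a power of $4$. We say that $\mu$ is \emph{$K$-good} if $H(\La_K)\le K^{d-1/4}$. By the entropy inequality $\mu(E)\le(H+\log2)/\log(1/\pi(E))$, for events $E$ in a given box,
\begin{equation}\label{eq:entineq}
H\le CK^{d-1/4}\ \text{ and }\ \pi(E)\le e^{-cK^d}\quad\text{imply}\quad\mu(E)\le CK^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:stage}
Let $K$ be large and let the initial law $\mu$ be $K$-good.
\begin{enumerate}[(i)]
\item With probability at least $1-CK^{-1/4}$, the box $\La_K$ meets $A(t)\cup W$ at all times $t\le K^{3/2}$.
\item There are $t\le K^{3/2}$ and an event $\cG$ such that $\mu_t(\cG^c)\le CK^{-1/6}$ and $\mu_t(\cdot\,|\,\cG)$ is $4K$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:local}, $H_t(\La_{K/4})\le CK^{d-1/4}$ for $t\le K^{3/2}$, both for the process and for the stopped process. Applying \eqref{eq:entineq} to the stopped process and to the event that $\La_{K/4}$ is healthy gives (i).

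For (ii), Lemma \ref{lem:local} with $m=4K$ provides $t\le K^{3/2}$ with $D_t(\La_{4K})\le CK^{d-3/2}$. Split $\La_{4K}$ into a grid of $\ell$-cells, where $\ell=\ell_K$. Let $I$ be the number of pairs of cells sharing a face, of which exactly one is healthy. If $Q$ is the union of two cells sharing a face, then \eqref{eq:gap} with $g=\sqrt{f_Q}$ shows that this pair is counted with $\mu_t$-probability at most $CD_t(Q)+Cp^{\ell^d}$. Hence $\mu_t(I)\le CK^{d-3/2}$, and $I\le K^{d-4/3}$ except with probability $CK^{-1/6}$.

On that event, by the isoperimetric inequality in the grid, either the healthy cells or the infected cells number at most $CKI\le CK^{d-1/3}$. In the second case $\La_{K/4}$ contains only $o(K^d)$ infections, which has probability at most $CK^{-1/4}$ by \eqref{eq:entineq}. So we may take $\cG=\{|Z|\le CK^{d-1/3}\}$. Lemma \ref{lem:cells} bounds the conditioned entropy by $C\ell^dK^{d-1/3}\le(4K)^{d-1/4}$.
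\end{proof}

\subsection{Proof of Proposition \ref{prop:drift}}
Fix a power of four $K_0$ so large that the error terms of Lemma \ref{lem:stage}, summed over the scales $4^jK_0$, are less than $1/8$. Let $K$ be a much larger power of four. Iterating the lemma and then using \eqref{eq:entineq}, we obtain the following. For every $K_0$-good initial law there is a time $t_*\le K^{3/2}$ such that, with probability at least $3/4$,
\begin{equation}\label{eq:success}
\begin{gathered}
\La_{K/4}\text{ meets }A(t)\cup W\text{ for all }t\le t_*,\text{ and}\\
\text{all }2^d\text{ cubes }\{x:K/2\le\pm x_i\le K\ \forall i\}\text{ are infected at time }t_*.
\end{gathered}
\end{equation}

Write $R=R_y$ and suppose that $R(0)\ge2K$. After a translation, the origin is a point of $A\cup W$ closest to $y$. Every non-empty configuration in $\La_{K_0}$ can be reached by a bounded number of flips: infect the whole box, then adjust the vertices from the leaves of a spanning tree rooted at an infection of the target. So each such configuration has probability at least $c_0=c_0(K_0)>0$ at time one. Using extra randomness, we can therefore define at time one an event of probability $c_0$, called \emph{success}, given which the law in $\La_{K_0}$ is $\hat\pi_{\La_{K_0}}$. This law is $K_0$-good.

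In the absence of success let $\tau=1$. Otherwise let $\tau$ be the minimum of $1+t_*$ and the first time after time one at which $\La_{K/4}$ misses $A\cup W$. The time $t_*$ can be chosen rational, and thus measurably in $A$.

In case of success, we always have $R(\tau)\le R(0)+K/4+1$. On the event \eqref{eq:success} we have $R(\tau)\le R(0)-K/2$. Thus $X=\max\{R(\tau)-R(0),-K/2\}$ satisfies
\[
\bbE X\le2d+c_0\Big(-\frac34\cdot\frac K2+\frac14\Big(\frac K4+1\Big)\Big)\le-1,
\]
once $K$ is fixed large enough.

Now $1\le\tau\le\bar\tau:=1+K^{3/2}$, and $|X|$ has uniformly bounded exponential moments. So there are $\lambda,c>0$ such that $\bbE e^{c\tau+\lambda X}\le1$. Setting $\tau=1$ when $R(0)<2K$, we get for every initial state
\[
\bbE\big(e^{c\tau+\lambda R(\tau)}\big)\le e^{\lambda R(0)}+C .
\]
Iterate the construction to obtain stopping times $0=\tau_0<\tau_1<\cdots$. Then
\[
e^{c\tau_k+\lambda R(\tau_k)}-C\sum_{j<k}e^{c\tau_j}
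\]
is a supermartingale. Stop it at the first $k$ with $\tau_k\ge t-\bar\tau$, so that $\tau_k\le t$. Since the $\tau_j$ are at least one unit apart, the sum is at most $Ce^{ct}$. Hence $\bbE e^{\lambda R(\tau_k)}\le C(1+e^{\lambda R(0)-ct})$. The Poisson bound on $R(t)-R(\tau_k)$ completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:spread}}
Take $\kappa\ge\lambda/c$ and write $\ell=\ell_L$. Part (a) follows from the proposition and the strong Markov property at $T(x)$.

For (b), suppose that $R_y\le\ell$ at some time. After a further time $\kappa\ell$ we have $R_y\le C$ with probability at least $1/2$. So $y$ is reached within time $\kappa\ell+1$ with probability at least $c$. Make $\ell$ such attempts in succession, starting at time $T(x)+\kappa|x-y|$. By the proposition, all of them begin with $R_y\le\ell$, except with probability $C\ell e^{-\lambda\ell}$. Hence \eqref{eq:lip} fails for a given pair $x,y$ with probability at most $Ce^{-c\ell}$, and a union bound concludes.

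For (c), the centre $y$ of a healthy cell has $R_y\ge\ell/3$. So $\mu_t(|Z|)\le CL^de^{-\lambda\ell/3}$ for $t\ge\kappa\ell$. For these times, \eqref{eq:prod} and Lemma \ref{lem:cells} give
\[
\frac d{dt}H_t(V)\le-c\ell^{-d}H_t(V)+L^{-10}.
\]
The claim follows from the Gr\"onwall and Pinsker inequalities. \qed

\section{Restarting the process}\label{sec:restart}
For the process on $\Z^d$, with $W=\emptyset$, and for $z\in\Z^d$ and $t\ge2$, let
\[
\phi(z,t)=\bbP_{\pi^G}\big(T(z)>t\big),\qquad G=\La_{\ell_t}.
\]
By \eqref{eq:mono}, $\phi$ is non-increasing in $t$. The next proposition is our substitute for subadditivity.

\begin{proposition}\label{prop:restart}
Let $L$ be large and $r=r_L$. Let $W$ be arbitrary and $\nu$ admissible. Let $0\le s\le L$, $2\le t\le L$ and $z,x_1,\dots,x_w\in\La_L$. Suppose that the $x_i$ are at distance at least $4\kappa(t+|z|+r)$ from each other and from $W$. Then
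\[
\bbP_\nu\big(T(x_i)\le s\text{ and }T(x_i+z)>s+t+r\text{ for all }i\le w\big)\le3\phi(z,t)^w+wL^{-1/2}.
\]
\end{proposition}
\begin{proof}
Write $\ell=\ell_L$. By finite speed of propagation, we may add the complement of $\La_{CL}$ to $W$ at the cost of an error $L^{-10}$. Then $V$ is finite. Let $f_\sigma$ be the density of $\nu_\sigma$ on $V$.

\emph{Step 1: choice of the restarting points.} For $y\in\Z^d$ with $|y|\le r/(4\kappa)$ and $\sigma\in[s+r/4,s+r/2]$, put
\[
G_i=x_i+y+\La_\ell,\qquad \Delta(y,\sigma)=\sum_{i\le w}\cD_{G_i}\big(\sqrt{f_\sigma}\big).
\]
By \eqref{eq:prod}, $\int_0^\infty\cD_V(\sqrt{f_\sigma})\,d\sigma\le CL^d$. Averaging over $(y,\sigma)$, we find a deterministic pair for which
\[
\Delta\le Cw\ell^dL^dr^{-d-1}\le Cw\ell^dL^{-5/8}.
\]
Fix this pair and let $G=\bigcup_iG_i$. Let $E$ be the event that every $G_i$ is infected, and let
\[
F(A)=\bbP_A\big(\text{all the vertices }x_i+y+z\text{ stay healthy during }[0,t]\big).
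\]
Suppose that the event in the statement occurs. By Corollary \ref{cor:spread}(a) and (b), outside an event of probability $wL^{-9}$ we have $A(\sigma)\in E$ and
\[
T(x_i+y+z)>s+t+r-r/4-\ell^3>\sigma+t\qquad\text{for all }i.
\]
By the Markov property, it remains to bound $\nu_\sigma(\id_EF)$.

\emph{Step 2: resampling $G$.} Let $g=\sqrt{f_\sigma}$, and let $\bar g$ be its average under $\bigotimes_i\hat\pi_{G_i}$. Tensorizing \eqref{eq:gap} gives $\pi(\id_E(g-\bar g)^2)\le C\Delta$. Moreover $\bar g^2\le\pi_Gf_\sigma/\pi(E)$, and $\pi(E)\ge1-|\La_L|p^{\ell^d}\ge2/3$. Therefore
\[
\nu_\sigma(\id_EF)=\pi(g^2\id_EF)\le2\pi(\bar g^2F)+C\Delta\le3\nu_\sigma(\pi_GF)+C\Delta .
\]

\emph{Step 3: erasing the past.} By Proposition \ref{prop:comp}, $\nu_\sigma(\pi_GF)\le\pi^G(F)$. The balls of radius $\kappa(t+r)$ around the vertices $x_i+y+z$ are disjoint and miss $W$. The $i$-th ball also misses $G_j$ for $j\ne i$. Finite speed of propagation and \eqref{eq:mono} now give $\pi^G(F)\le\phi(z,t)^w+wL^{-9}$. The error terms add up to at most $wL^{-1/2}$.
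\end{proof}

\section{The time constant}\label{sec:constant}
In this section $W=\emptyset$. For $z\in\R^d$ define
\[
\|z\|=\inf\big\{a>0:\ \phi([nz],an)\to0\text{ as }n\to\infty,\ n\in\R\big\}.
\]
By \eqref{eq:mono} and \eqref{eq:lip}, for $z,z'\in\La_L$,
\begin{equation}\label{eq:lipphi}
\phi\big(z',t+\kappa|z-z'|+\ell_L^3\big)\le\phi(z,t)+L^{-10}.
\end{equation}
In particular, rounding to $\Z^d$ plays no role.

The function $\|\cdot\|$ is positively homogeneous and invariant under the symmetries of the lattice. Finite speed of propagation and \eqref{eq:lip} give $|z|/\kappa\le\|z\|\le\kappa|z|$. Proposition \ref{prop:restart} with $w=1$ gives the triangle inequality. Hence $\|\cdot\|$ is a norm.

By construction it is an upper bound for the passage times. The main result of this section is the matching lower bound.

\begin{theorem}\label{thm:lln}
If $0<a<\|z\|$, then $\phi([nz],an)\to1$ as $n\to\infty$.
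\end{theorem}

The key input is a finite-size criterion. Let $\beta=1/(16d)$.

\begin{proposition}\label{prop:crit}
There is $\e_0>0$ such that, if $z\in\Z^d$, $t^{-1/4}\le\e\le\e_0$ and $\phi(z,t)\le\e$, then $\|z\|\le t(1+C\e^\beta)$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:crit}}
We first pass from one scale to the next.

\begin{lemma}\label{lem:lanes}
Under the assumptions of the proposition, let $w=\lfloor\e^{-\beta}\rfloor$. For every integer $n\in[w^2,w^6]$,
\[
\phi\big(nz,\,nt(1+C/w)\big)\le\e/2 .
\]
\end{lemma}
\begin{proof}
Note that $t\ge\e_0^{-4}$ is large, and that $|z|\le2\kappa t$ by finite speed of propagation. Choose a coordinate in which $z$ attains its sup norm. Since $d\ge2$, we can take $h\in\Z^d$ of length $\lceil C_1t\rceil$ along a different coordinate axis. For $1\le i\le w$, the $i$-th \emph{lane} consists of the points
\[
x_{ij}=ih+jz,\qquad 0\le j\le n.
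\]
Looking at the two chosen coordinates, we see that distinct lanes are at distance at least $|h|/2$.

Take $L=C_3nt$ and $r=r_L$, where $C_1\ll C_2\ll C_3$ are large constants. Since $w\le t^{1/(64d)}$, we have $r\le t/w$. So points of distinct lanes satisfy the separation condition of Proposition \ref{prop:restart}.

Start the process from $\pi^G$ with $G=\La_{\ell_t}$. Except with probability $\e/4$, the initial state is non-empty and \eqref{eq:lip} holds. In that case, for all $i$,
\begin{equation}\label{eq:ends}
T(x_{i0})\le s_0:=C_2wt,\qquad T(nz)\le T(x_{in})+C_2wt .
\end{equation}

Let $s_k=s_0+k(t+r)$. Say that lane $i$ \emph{stalls at step $k$} if
\[
T(x_{ij})\le s_k\quad\text{and}\quad T(x_{i,j+1})>s_{k+1}\qquad\text{for some }j<n .
\]
Apply Proposition \ref{prop:restart} to pairs of points. By a union bound, the probability that two distinct lanes stall at a common step $k<2n$ is at most
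\[
2w^2n^3\big(3\e^2+2t^{-1/2}\big)\le10\,w^{20}\e^2\le10\,\e^{11/8}\le\e/4 .
\]

Suppose that this does not happen, and that \eqref{eq:ends} holds. Let $k=\lceil n/(1-1/w)\rceil$. At most one lane stalls at each of the first $k$ steps, so some lane $i$ stalls at most $k/w$ times. At each of its other steps, the initial segment of this lane which has been reached grows by at least one point, unless it is already complete. Hence $T(x_{in})\le s_k$. Using $n\ge w^2$ and $r\le t/w$,
\[
T(nz)\le2C_2wt+k(t+r)\le nt(1+C/w).
\]
The lemma follows from \eqref{eq:mono}.
\end{proof}

Now let $\e^{(j)}=2^{-j}\e$ and $w_j=\lfloor(\e^{(j)})^{-\beta}\rfloor$, and set
\[
K_j=\prod_{i<j}w_i^2,\qquad t^{(j)}=K_jt\prod_{i<j}(1+C/w_i)\le K_jt(1+C\e^\beta).
\]
Since $w_i\ge4$, we have $(t^{(j)})^{-1/4}\le\e^{(j)}$. By induction, the lemma gives $\phi(K_jz,t^{(j)})\le\e^{(j)}$ for all $j$.

Given a large real number $m$, choose $j$ with $K_{j+1}\le m<K_{j+2}$ and let $n=\lfloor m/K_j\rfloor$. Then $n\in[w_j^2,w_j^6]$, so one more application of the lemma gives
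\[
\phi\big(nK_jz,\ mt(1+C\e^\beta)\big)\le\e^{(j)} .
\]
As $m\to\infty$ we have $\e^{(j)}\to0$ and $m-nK_j=o(m)$. The proposition follows from \eqref{eq:lipphi}. \qed

\subsection{Proof of Theorem \ref{thm:lln}}
The idea is that a fast passage which has positive probability is very likely to occur on one of many parallel routes. At a smooth point of the unit sphere, the detour to these routes costs almost nothing.

By \eqref{eq:lipphi}, it suffices to treat a dense set of $z$. By Alexandrov's theorem \cite[Section 6.4]{EG}, a convex function has a second order expansion at almost every point. We may thus assume that $\|\cdot\|$ has one at $z\neq0$. Since $d\ge2$, we can choose $y$ orthogonal to the gradient at $z$, with $|y|=5\kappa(a+|z|)$. For $w$ large, $k=w^3$ and $1\le i\le w$,
\begin{equation}\label{eq:detour}
\|kz\pm iy\|\le k\|z\|+O(w^2/k)=k\|z\|+O(1/w),
\end{equation}
with constants depending on $z$ and $y$.

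Let $\delta=\|z\|-a$. Suppose by contradiction that $\phi([nz],an)\le\theta$ for some $\theta\in(0,1)$, along a sequence $n\to\infty$. Fix $w$ so large that the error in \eqref{eq:detour} is less than $\delta/4$. Let
\[
s=n\big(k\|z\|+\delta/4\big),\qquad x_i=[n(kz+iy)],\qquad x=[n(2k+1)z].
\]
Start the process from $\pi^G$ with $G=\La_{\ell_s}$. Take for $L$ a large multiple of $n$, depending on $w$, so that $r=r_L=o(n)$. As $n\to\infty$ along the sequence, the following three events occur.
\begin{enumerate}[(1)]
\item With probability $1-o(1)$, we have $T(x_i)\le s$ for all $i$. This follows from \eqref{eq:detour} and the definition of the norm.
\item With probability at least $1-3\theta^w-o(1)$, we have $T(x_i+[nz])\le s+an+r$ for some $i$. This follows from (1) and Proposition \ref{prop:restart}, applied to $x_1,\dots,x_w$.
\item With probability $1-o(1)$, if the inequality in (2) holds for some $i$, then $T(x)\le2s+an+2r$. Indeed $x-x_i-[nz]=n(kz-iy)+O(1)$. So we can use \eqref{eq:detour} and apply Proposition \ref{prop:restart} to each of the points $x_i+[nz]$ separately.
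\end{enumerate}
Now $2s+an=n((2k+1)\|z\|-\delta/2)$. Hence, for large $n$ in the sequence,
\[
\phi\big(x,\ n((2k+1)\|z\|-\delta/3)\big)\le4\theta^w .
\]
Apply Proposition \ref{prop:crit} with $\e=4\theta^w$, divide by $n$ and let $n\to\infty$. We get
\[
(2k+1)\|z\|\le\big((2k+1)\|z\|-\delta/3\big)\big(1+C\theta^{\beta w}\big).
\]
Since $k=w^3$, this is false for $w$ large. \qed

\section{Limit shape and cutoff}\label{sec:end}
\subsection{Proof of Theorem \ref{thm:shape}}
We prove (a) for all three models. We do so both for a fixed finite initial set $A\ne\emptyset$ and for the $t$-dependent initial law $\pi^G$, $G=\La_{\ell_t}$. In both cases we claim that, for $z\in\R^d$ and $a>0$,
\begin{equation}\label{eq:pt}
\lim_{t\to\infty}\bbP\big(T([tz])\le at\big)=\begin{cases}1&\text{if }\|z\|<a\le1,\\ 0&\text{if }1\le a<\|z\|.\end{cases}
\end{equation}
For $\pi^G$, this follows from \eqref{eq:mono}, the definition of the norm, and Theorem \ref{thm:lln}.

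For a fixed set $A$, note that $\delta_A\le q^{-|A|}\pi^A$. The second line of \eqref{eq:pt} then follows from \eqref{eq:mono} and Theorem \ref{thm:lln}. The first line follows from Proposition \ref{prop:restart} with $\nu=\pi^A$, $w=1$, $s=0$ and $x_1\in A$.

For the inner inclusion, apply \eqref{eq:pt} with $a=1-\e/2$ to a sufficiently fine finite net of $\{\|z\|\le1-\e\}$, and then use \eqref{eq:lip}.

For the outer inclusion, note that the infection spreads by nearest neighbour steps. If it leaves $\cK_{(1+\e)t}$ by time $t$, then it has reached a vertex within bounded distance of the sphere $\{\|x\|=(1+\e)t\}$. On the event \eqref{eq:lip}, some point $z$ of a fixed fine net of $\{\|z\|=1+\e\}$ then satisfies $T([tz])\le(1+\e/2)t$. By \eqref{eq:pt} this has vanishing probability, and (a) is proved.

For (b), let $L=Ct$. Tile $\Z^d$ with $\ell_L$-cells, and let $V$ be the union of those which meet $\cK_{(1-\e/2)t}$. Let $\delta>0$ be small in terms of $\e$. By (a) and Corollary \ref{cor:spread}(a), with probability $1-o(1)$ every vertex of $V$ is within distance $\ell_L$ of $A((1-\delta)t)$.

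From time $(1-\delta)t$ on, run the process with $W=\Z^d\setminus V$. By finite speed of propagation, with probability $1-o(1)$ this does not change $A(t)\cap\cK_{(1-\e)t}$. Corollary \ref{cor:spread}(c) concludes the proof. \qed

\subsection{Proof of Theorem \ref{thm:cutoff}}
\emph{Lower bound.} We first check that a model and its dual have the same norm. Let $G=\La_{\ell_t}$ and $G'=[tz]+G$. By the previous proof and Corollary \ref{cor:spread}(a), the left side of \eqref{eq:hit} tends to $0$ if $\|z\|<1$, and to $1$ if $\|z\|>1$. The same holds for the right side, with the norm of the dual model. So the two norms agree.

Now let $W=\Z^d\setminus\La_n$, $t=(1-\e)t_n$ and $G=\La_{\ell_t}$. Averaging Lemma \ref{lem:dual} over $B\sim\pi^G$ and using $\chi_B(\emptyset)=1$, we get
\[
\bbP_\emptyset\big(A(t)\cap G=\emptyset\big)=\bbP_{\pi^G}\big(B\text{ is not killed by time }t\big).
\]
The process $B$ cannot be killed before it reaches a vertex $x$ with $|x|=n$, and until then it evolves as the dual model on $\Z^d$. By convexity and lattice symmetry, such a vertex has $\|x\|\ge n\|e_1\|=t_n$. The outer inclusion for the dual model shows that the right side tends to one. Since $\pi(A\cap G=\emptyset)\to0$, we conclude that $d_n(\delta_\emptyset,t)\to1$.

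\emph{Upper bound.} All the estimates below are uniform over admissible $\nu$. Let $W=\Z^d\setminus\La_n$ and $L=Cn$, and fix a small $\delta>0$.

Consider a vertex $y$ with $|y|\le(1-\delta)n$. By symmetry we may assume that $y_1\le0$. Let
\[
x_0=\big(-\lfloor(1-\delta)n\rfloor,y_2,\dots,y_d\big),\qquad z=\lfloor\delta^2n\rfloor e_1,\qquad x_j=x_0+jz .
\]
Choose $J$ with $J|z|\le n$ and $|x_J-y|\le\delta^2n$. The points $x_0,\dots,x_J$ are at distance at least $\delta n$ from $W$.

Since $T=0$ on $W$, the bound \eqref{eq:lip} gives $T(x_0)\le2\kappa\delta n$ with probability $1-o(1)$. For $\delta$ small, Proposition \ref{prop:restart} applies at each $x_j$, with $w=1$ and $t=(1+\delta)\|z\|$. Here $\phi(z,t)\to0$, and the number $J\le2\delta^{-2}$ of steps is bounded. Therefore, with probability $1-o(1)$,
\[
T(y)\le t_n+C\delta n .
\]

Apply this to a bounded number of vertices $y$ which form a $2\delta n$-net of $\La_n$, and use \eqref{eq:lip}. With probability $1-o(1)$, the same bound then holds for all $y\in\La_n$ at once, with a larger constant $C$. By Corollary \ref{cor:spread}(a), with probability $1-o(1)$ we have $R_y(t_n+C\delta n)\le\ell_L$ for all $y\in\La_n$. Corollary \ref{cor:spread}(c) now gives
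\[
d_n\big(\nu,\ t_n+C\delta n+\ell_L^{d+2}\big)\to0 .
\]
Since $\delta$ is arbitrary and $d_n(\nu,\cdot)$ is non-increasing, the theorem follows. \qed

\end{document}
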